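# Stable solutions of semilinear equations with measurable coefficients: the optimal dimension is six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stable solutions of $-\operatorname{div}(A\nabla u)=f(u)$ with zero Dirichlet data, where $A$ is symmetric, measurable and uniformly elliptic, and $f$ is positive, nondecreasing, convex and superlinear. We prove that they are bounded if $n\le 6$, in every bounded domain and with no growth condition on $f$. For every $n\ge7$ we construct an unbounded one. In Lipschitz domains of any dimension we bound $f(u)^{1+\gamma}$ in $H^1$ for some $\gamma>0$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded connected open set. Let $L=\operatorname{div}(A\nabla\,\cdot)$, where $A$ is symmetric and measurable and, after normalization, $I\le A\le\Lambda I$. Write
$$\mathcal E(\phi,\psi)=\int_\Omega A\nabla\phi\cdot\nabla\psi,\qquad \mathcal E(\phi)=\mathcal E(\phi,\phi).$$
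We consider
$$-Lu=f(u)\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1}$$
A *solution* is a nonnegative $u\in H^1_0(\Omega)$ such that $f(u)\psi\in L^1$ and $\mathcal E(u,\psi)=\int f(u)\psi$ for all $\psi\in H_0^1$. It is *stable* (or semistable) if
$$\int_\Omega f'(u)\psi^2\le\mathcal E(\psi)\qquad\text{for all }\psi\in H^1_0(\Omega). \tag{2}$$
We call $f\in C^{1,1}_{\rm loc}([0,\infty))$ *admissible* if it is convex and nondecreasing, $f(0)>0$, and $f(r)/r\to\infty$ as $r\to\infty$.

For admissible $f$, let $\lambda^*\in(0,\infty)$ be the supremum of those $\lambda$ for which (1), with $\lambda f$ in place of $f$, has a bounded solution. The minimal solutions $u_\lambda$, $\lambda<\lambda^*$, are stable and increase to the *extremal solution* $u^*$; see [CR, BV].

### Previous results

For measurable coefficients, in smooth domains, the best results I know are the following.

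* For all admissible $f$, Nedev's argument [N] gives an $L^\infty$ bound for $n\le3$ and an $H^1_0$ bound for $n\le5$.
* Cabré, Sanchón and Spruck [CSS, Theorem 1.1] assume that $f'\le C_\varepsilon f^{1+\varepsilon}$ for every $\varepsilon>0$. They obtain an $L^\infty$ bound for $n\le5$ and an $H^1_0$ bound for $n\le9$. For $n\ge6$ they bound $f(u)$ in $L^q$ for $q<\frac n{n-4}$, and $u$ in $L^q$ for $q<\frac n{n-6}$. If $f'\le Cf^{1-\varepsilon}$, they obtain an $L^\infty$ bound for $n<6+\frac{4\varepsilon}{1-\varepsilon}$ [CSS, Theorem 1.2].
* Aghajani [A] weakened the hypothesis for $n\le5$ to $f'(r)\le C(rf(r))^{2-\varepsilon}$ for large $r$. Dimensions up to $9$ are reached under conditions on $ff''/f'^2$; see [CR, A].

More is known for regular coefficients. For $L=\Delta$ in $C^3$ domains, Cabré, Figalli, Ros-Oton and Serra [CFRS] proved boundedness in the optimal range $n\le9$, and a $W^{1,2+\varepsilon}$ bound in all dimensions. Erneta [E] extended these estimates to Lipschitz coefficients and $C^{1,1}$ domains. These proofs differentiate the equation and do not apply to measurable coefficients. For $L=\Delta$, Figalli and Franceschini [FF] recently proved higher integrability of $f'(u)$ under additional hypotheses on $f$. An $H^3$ bound in all dimensions was known for radial solutions [CC].

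### New results

**Theorem 1.** *Assume one of the following:*

* **(A)** *$n\le6$, with no regularity assumption on $\Omega$;*
* **(B)** *$n$ is arbitrary and $\Omega$ is Lipschitz.*

*There is $\gamma>0$ such that, for every admissible $f$ and every stable solution $u$ of (1), the function $f(u)^{1+\gamma}-f(0)^{1+\gamma}$ belongs to $H_0^1(\Omega)$ and*
$$\int_\Omega\big|\nabla f(u)^{1+\gamma}\big|^2+\int_\Omega f'(u)f(u)^{2+2\gamma}\le C. \tag{3}$$
*In case (A), $\gamma=\gamma(n,\Lambda)$ and $C=C(n,\Lambda,|\Omega|,f)$. In case (B), $\gamma=\gamma(L,\Omega)$ and $C=C(L,\Omega,f)$.*

**Corollary 2.** *Let $f$ be admissible, and let $u$ be a stable solution or the extremal solution. The following hold, with bounds independent of $u$.*

1. *If $n\le6$, then $u\in L^\infty(\Omega)$, for every bounded domain $\Omega$.*
2. *If $n\ge7$ and $\Omega$ is Lipschitz, then $u\in H^1_0$, $f(u)\in L^p$ for some $p>\frac{2n}{n-2}$, and $u\in L^q$ for some $q>\frac{2n}{n-6}$.*
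3. *If $\Omega$ is Lipschitz and $f'\le Cf^{1-\varepsilon}$ for some $\varepsilon\in(0,1)$, then $u\in L^\infty$ whenever $n\le6+\frac{4\varepsilon}{1-\varepsilon}$, endpoint included.*
4. *If $L=\Delta$ and $\Omega$ is smooth, then $u\in H^3(\Omega)$ in every dimension.*

To my knowledge, (3), part 4, and part 1 in general nonsmooth domains are new even for the Laplacian.

The next theorem shows that parts 1–3 are sharp. We write $X\asymp Y$ if $X/Y$ lies between two positive constants.

**Theorem 3.** *Let $\beta>0$ and $n>2+2\beta$. There are a ball $B$ centered at $0$, a radial function $a\asymp1$, and $f\in C^\infty([0,\infty))$ with*
$$f(r)\asymp(1+r)^{1+2/\beta},\qquad f'(r)\asymp(1+r)^{2/\beta},$$
*such that (1), with $A=aI$ and $\Omega=B$, has a stable solution with $1+u\asymp|x|^{-\beta}$.*

*If $n>6+2\beta$, then $f$ can be chosen convex. In that case $\lambda^*=1$ and $u=u^*$.*

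This has four consequences.

* The $L^\infty$ bound fails in every dimension $n\ge7$. So the open problem stated in [CSS], to prove such a bound for $n\le9$, has a negative answer for the class of operators considered there, even for convex $f$.
* Letting $\beta\uparrow\frac{n-6}2$ shows that $\frac{2n}{n-2}$ and $\frac{2n}{n-6}$ are the largest exponents in part 2 that are valid for all $L$.
* Taking $\beta=\frac{2\varepsilon}{1-\varepsilon}$ shows that the range of dimensions in part 3 is optimal for every $\varepsilon$.
* Convexity cannot be dropped from part 1 when $n\ge3$.

We do not decide whether extremal solutions for the Laplacian in rough domains are bounded when $7\le n\le9$.

**Idea of the proof.** The function $f(u)$ solves the linearized equation up to the defect $f''(u)A\nabla u\cdot\nabla u$. Stability bounds this defect in $H^{-1}$. There is no pointwise comparison between the defect and $f'(u)f(u)$, since $f''$ may vanish on long intervals. We show that a comparison does hold after smoothing by the heat semigroup. The reason is that, by (2), a function with Rayleigh quotient at most $M/2$ has at least half of its $L^2$ mass in $\{f'(u)\le M\}$.

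## 2. The heat semigroup

Write $\|\cdot\|$ for the $L^2(\Omega)$ norm. Let $P_t=e^{tL}$ be the Dirichlet heat semigroup. It satisfies $P_t1\le1$, and its symmetric kernel obeys Aronson's bound
$$0\le p_t(x,y)\le Ct^{-n/2}e^{-c|x-y|^2/t}, \tag{4}$$
with constants depending only on $n$ and $\Lambda$, in any domain [D, Chapter 3].

For $v\in H_0^1$ and $\tau>0$, the spectral theorem gives
$$\mathcal E(v)=2\int_0^\infty\|LP_tv\|^2dt\le\frac{\|v\|^2}\tau+2\int_0^\tau\|LP_tv\|^2dt, \tag{5}$$
$$\int_0^\infty\|v-P_sv\|^2\,\frac{ds}{s^2}\le2\mathcal E(v). \tag{6}$$
Also, if $v\in H^1_0$, $g\in L^2$ and $-Lv\ge g$ weakly, then
$$v-P_sv\ge\int_0^sP_\sigma g\,d\sigma. \tag{7}$$
To see this, test with $\int_0^sP_\sigma\eta\,d\sigma$ for $0\le\eta\in L^2$.

We need to know that nonnegative functions decay slowly under $P_t$.

**Lemma 4.** *Let $0\le\nu\in L^2(\Omega)$ and $0<t\le s$. The inequality*
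$$\|P_t\nu\|^2\le D\,(s/t)^d\,\|P_s\nu\|^2 \tag{8}$$
*holds in each of the following cases.*

*(a) $\nu=0$ a.e. on $\{P_s1<\frac12\}$. Here $D,d$ depend only on $n,\Lambda$.*

*(b) $\Omega$ is Lipschitz and $s\le s_0$. Here $D,d,s_0>0$ depend only on $L,\Omega$.*

*Proof.* (a) Extend all functions by zero and tile $\mathbb R^n$ by cubes $J$ of side $\sqrt s$. By (4), there is a concentric dilate $J^*$ of $J$, by a factor depending only on $n,\Lambda$, such that $\int_{\Omega\setminus J^*}p_s(x,y)\,dx\le\frac14$ for $y\in J$. Where $\nu(y)>0$ we have $\int p_s(x,y)\,dx\ge\frac12$. Hence $\int_J\nu\le4\int_{J^*}P_s\nu$. The Cauchy–Schwarz inequality and the bounded overlap of the $J^*$ give
$$\sum_J\Big(\int_J\nu\Big)^2\le Cs^{n/2}\|P_s\nu\|^2.$$
On the other hand, since $t\le s$, the bound (4) for $p_{2t}$ gives
$$\|P_t\nu\|^2\le Ct^{-n/2}\iint e^{-c|x-y|^2/(2s)}\nu(x)\nu(y)\,dx\,dy\le Ct^{-n/2}\sum_J\Big(\int_J\nu\Big)^2.$$

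(b) We use the two-sided estimate of Lierl and Saloff-Coste [LS, Theorem 1.1 and its general form in Section 7]. It covers symmetric measurable coefficients in bounded inner uniform domains, and in a Lipschitz domain it reads as follows. Let $\varphi>0$ be the first Dirichlet eigenfunction of $L$. For small $r$, let $x_r\in\Omega$ satisfy $|x-x_r|\le Cr$ and $\operatorname{dist}(x_r,\partial\Omega)\ge cr$. Put $k_t(x)=t^{-n/4}\varphi(x)/\varphi(x_{\sqrt t})$. Then, for small $t$,
$$c\,k_t(x)k_t(y)e^{-c_1|x-y|^2/t}\le p_t(x,y)\le C\,k_t(x)k_t(y)e^{-c_2|x-y|^2/t}.$$

Fix $N\ge\max\{2,c_1/c_2\}$. The interior Harnack inequality, applied along a chain of boundedly many balls, gives $\varphi(x_{\sqrt{Nt}})\le C\varphi(x_{\sqrt t})$. Hence there are $D_1\ge1$ and $s_0>0$ such that $p_t\le D_1p_{Nt}$ for $t\le s_0$. Let $j\ge0$ be the least integer with $N^jt\ge s$. Then
$$\|P_t\nu\|\le D_1^j\|P_{N^jt}\nu\|\le D_1^j\|P_s\nu\|,$$
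and $j\le1+\log_N(s/t)$. ∎

## 3. Consequences of stability

In Sections 3 and 4, $u$ is a **bounded** stable solution. We fix admissible functions $\underline f,\overline f$ and prove estimates that are uniform over all admissible $f$ with $\underline f\le f\le\overline f$. For such $f$, convexity gives
$$\frac{\underline f(r)-\overline f(0)}r\le f'(r)\le\overline f(r+1). \tag{9}$$
Constants $C$ have the dependence stated in Theorem 1, with $\underline f,\overline f$ in place of $f$.

Put
$$F=f(u),\qquad V=f'(u),\qquad \Gamma=A\nabla u\cdot\nabla u,\qquad Q(\phi,\psi)=\mathcal E(\phi,\psi)-\int V\phi\psi.$$
By (2), $0\le Q(\psi):=Q(\psi,\psi)\le\mathcal E(\psi)$.

For $M\ge f'(0)$ let $\theta_M=\max\{r:f'(r)\le M\}$. Then $f'(\theta_M)=M$ and $\{V\le M\}=\{u\le\theta_M\}$. For $M<f'(0)$ put $\theta_M=0$. The map $M\mapsto\theta_M$ is nondecreasing. By (9), $\theta_M\to\infty$ as $M\to\infty$, uniformly in $f$.

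If $\Psi\in C^{1,1}_{\rm loc}$ and $\Psi(0)=0$, then $\Psi(u)\in H^1_0$ and
$$-L\Psi(u)=\Psi'(u)F-\Psi''(u)\Gamma \tag{10}$$
against test functions $\psi\in H^1_0\cap L^\infty$. This follows by testing (1) with $\Psi'(u)\psi$. Inequalities $-Lv\ge g$ with $v\in H^1_0$ and $g\in L^2$ obtained in this way extend to all nonnegative $\psi\in H^1_0$ by truncation.

The first lemma is Nedev's estimate [N]; see also [CSS, Lemma 2.3].

**Lemma 5.** *Let $H(r)=\int_0^r(f-f(0))f''$. Then $\int V+\int VF+\int FH(u)\le C$.*

*Proof.* Let $w_0=F-f(0)$. By (10),
$$0\le Q(w_0)=f(0)\int Vw_0-\int w_0f''(u)\Gamma.$$
Testing (1) with $H(u)$ shows that the last integral equals $\int FH(u)$. Hence
$$\int FH(u)\le f(0)\int VF. \tag{11}$$
For $r\ge r_1$ we have
$$H(r)\ge(f(r_1)-f(0))(f'(r)-f'(r_1)). \tag{12}$$
Choose $r_1$ with $f(r_1)\ge5f(0)$, and then $r_2\ge r_1$ with $f'(r_2)\ge2f'(r_1)$. By (9), both can be chosen uniformly in $f$. Then $H\ge2f(0)f'$ on $[r_2,\infty)$, so (11) gives $2\int_{\{u>r_2\}}VF\le\int VF$. Therefore $\int VF\le2f(r_2)f'(r_2)|\Omega|$. The other two bounds follow from (11) and $F\ge f(0)$. ∎

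For $\gamma\in[0,1]$, set $\alpha=1+\gamma$ and let $\Phi=f^\alpha-f(0)^\alpha$, which is convex. Define
$$w=\Phi(u),\qquad W=F^\alpha,\qquad\mu=\Phi'(u)F=\alpha VW,\qquad E=\mathcal E(w).$$
Since $u$ is bounded, $E<\infty$ and $\mu\in L^\infty$. By (2) and Lemma 5,
$$\int VW^2\le2E+C. \tag{13}$$
Define $z=z_\gamma\in H^1_0$ by $-L(w+z)=\mu$. By (10),
$$-Lz=\Phi''(u)\Gamma\ge0.$$
In particular $z\ge0$ and $\mathcal E(z,w)\ge0$.

**Lemma 6.** *We have $\mathcal E(z_0)\le C$. For $\gamma\in(0,1]$ we have $\mathcal E(z_\gamma)\le7\gamma E+C_\gamma$.*

*Proof.* For all $\psi\in H^1_0$,
$$\mathcal E(z,\psi)+Q(w,\psi)=\gamma\int Vw\psi+\alpha f(0)^\alpha\int V\psi. \tag{14}$$
By Cauchy–Schwarz, (2) and Lemma 5, the right side is at most $(\gamma E^{1/2}+C)\mathcal E(\psi)^{1/2}$.

Taking $\psi=w$ gives $Q(w)\le\gamma E+CE^{1/2}$. When $\gamma=0$, (14) gives the better bound $Q(w)\le f(0)\int VF\le C$.

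Now take $\psi=z$. Since $Q$ is nonnegative, $|Q(w,z)|\le Q(w)^{1/2}\mathcal E(z)^{1/2}$. Hence
$$\mathcal E(z)^{1/2}\le\gamma E^{1/2}+C+Q(w)^{1/2}.$$
This proves the first claim. For $\gamma>0$ it gives $\mathcal E(z)\le6\gamma E+CE^{1/2}+C$, and Young's inequality gives the second. ∎

The next lemma replaces boundary regularity in case (A).

**Lemma 7.** *There is a function $Y\ge0$ with $\int VY^2\le C$ such that, for all $K\ge1$ and $M>f'(0)$,*
$$1-P_{K/M}1\le\frac{KY}{M\theta_M}\qquad\text{a.e. on }\{V>4M\}.$$

*Proof.* Let $y=f(\theta_{V/2})$ and $Y=y+z_0$. Where $V>0$ we have $\theta_{V/2}\le u$, so $y\le F$. Moreover $H(u)\ge(y-f(0))V/2$ there: this is trivial if $\theta_{V/2}=0$, and follows from (12) otherwise. Hence
$$Vy^2\le2FH(u)+f(0)VF.$$
Also $\int Vz_0^2\le\mathcal E(z_0)$. Lemmas 5 and 6 now give $\int VY^2\le C$.

Define $\Theta$ by $\Theta(0)=0$ and $\Theta'=\min\{M,(2M-f')_+\}$. Then $\Theta''\ge-f''$ a.e., and $\Theta'=0$ on $[\theta_{2M},\infty)$. By (10),
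$$-L(\Theta(u)-z_0)\le\Theta'(u)F\le Mf(\theta_{2M}).$$
Apply (7) to $z_0-\Theta(u)$ with $s=K/M$, and use $z_0\ge0$:
$$\Theta(u)-P_s\Theta(u)\le z_0+Kf(\theta_{2M}).$$
On $\{V>4M\}$ the right side is at most $KY$. On the same set $\Theta(u)=\max\Theta$, so the left side is at least $(\max\Theta)(1-P_s1)$. Finally, $\max\Theta\ge M\theta_M$, because $\Theta'=M$ on $[0,\theta_M]$. ∎

## 4. Proof of Theorem 1 for bounded solutions

The following lemma is the main step. It controls $\mu$ by the potential $z$ of the defect.

**Lemma 8.** *Let $K\ge8$, $M>f'(0)$, $s=K/M$ and $0<t\le s/4$. Suppose that*
$$0\le\nu\le\mu\mathbf 1_{\{V>4M\}}\qquad\text{and}\qquad\|P_t\nu\|^2\le e^{K/8}\|P_s\nu\|^2.$$
*Then*
$$\|P_t\nu\|^2\le32\,e^{K/8}s^{-2}\|z-P_sz\|^2.$$

*Proof.* Let $g=\int_{s/2}^sP_\sigma\nu\,d\sigma$. This is a nonnegative element of $H^1_0$.

*Step 1: a pointwise bound on $\{V\le M\}$.* Define $\Psi$ by $\Psi(0)=0$ and $\Psi'=(\Phi'-\Phi'(\theta_M))_+$, and put $\phi=\Psi(u)$. Then $\phi\ge0$, and $\phi=0$ on $\{V\le M\}$. On $\{V>M\}$,
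$$\Psi'(u)=\alpha\big(F^\gamma V-f(\theta_M)^\gamma M\big)\ge\alpha F^\gamma(V-M).$$
Since $\Psi''\le\Phi''$ a.e., (10) gives
$$-L(\phi+z)\ge\Psi'(u)F\ge\alpha(V-M)_+W\ge\nu/2.$$
By (7), $g/2\le(\phi-P_s\phi)+(z-P_sz)$. On $\{V\le M\}$ the first bracket equals $-P_s\phi\le0$. Therefore
$$0\le g\le2(z-P_sz)\qquad\text{a.e. on }\{V\le M\}. \tag{15}$$

*Step 2: the Rayleigh quotient of $g$.* We have $g=b(-L)\nu$, where $b(\xi)=\int_{s/2}^se^{-\sigma\xi}d\sigma$ satisfies
$$\tfrac s2e^{-s\xi}\le b(\xi)\le\tfrac s2e^{-s\xi/2}.$$
The lower bound and the hypothesis give
$$\|g\|^2\ge\frac{s^2}4\|P_s\nu\|^2\ge\frac{s^2}4e^{-K/8}\|P_t\nu\|^2. \tag{16}$$
The function $\xi e^{-s\xi/2}$ decreases for $\xi\ge2/s$, and $M/4\ge2/s$. Since $2t\le s/2$, for $\xi\ge M/4$ we obtain
$$\xi\,b(\xi)^2\le\frac{s^2}4\,\xi e^{-s\xi/2}e^{-2t\xi}\le\frac M4\cdot\frac{s^2}4e^{-K/8}e^{-2t\xi}.$$
Split the spectral integral for $\mathcal E(g)$ at $\xi=M/4$ and use (16):
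$$\mathcal E(g)\le\frac M4\|g\|^2+\frac M4\cdot\frac{s^2}4e^{-K/8}\|P_t\nu\|^2\le\frac M2\|g\|^2.$$

*Step 3: stability.* By (2) and Step 2,
$$M\int_{\{V>M\}}g^2\le\mathcal E(g)\le\frac M2\|g\|^2.$$
Together with (15), this yields
$$\|g\|^2\le2\int_{\{V\le M\}}g^2\le8\|z-P_sz\|^2.$$
The claim now follows from (16). ∎

**Choice of constants.** Take $D,d$ from Lemma 4(a) in case (A), and from Lemma 4(b) in case (B). In case (A) put $s_0=1$. Choose, in this order,
$$\delta=2^{-10},\qquad K\ge8\ \text{ with }\ D(K/\delta)^d\le e^{K/8},\qquad\gamma=\frac1{28\,(4+8e^{K/8})}.$$
Let $\tau\in(0,1]$ satisfy $K\tau/\delta\le s_0$ and $\delta/\tau>\overline f(1)$. By (9), $\delta/\tau>f'(0)$. In case (A) we will decrease $\tau$ once more below.

**Decomposition.** For $t\in(0,\tau)$ put $M=\delta/t$ and $s=K/M=Kt/\delta$. Define
$$N_t=\begin{cases}\{V>4M\}\cap\{P_s1<\frac12\}&\text{in case (A)},\\ \emptyset&\text{in case (B)},\end{cases}\qquad S_t=\{V>4M\}\setminus N_t.$$
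Let
$$I_1=\int_0^\tau\|P_t(\mu\mathbf 1_{\{V\le4M\}})\|^2dt,\quad I_2=\int_0^\tau\|P_t(\mu\mathbf 1_{S_t})\|^2dt,\quad I_3=\int_0^\tau\|P_t(\mu\mathbf 1_{N_t})\|^2dt.$$
We have $-LP_tw=P_t\mu+LP_tz$. Applying (5) to $w$ and to $z$ gives
$$E\le\tau^{-1}\|w\|^2+4\mathcal E(z)+8(I_1+I_2+I_3). \tag{17}$$

**The term $I_1$.** The condition $V\le4M$ means $tV\le4\delta$. Since $P_t$ is a contraction, Fubini's theorem and (13) give
$$8I_1\le32\,\delta\alpha^2\int VW^2\le\tfrac14E+C. \tag{18}$$

**The term $I_2$.** By Lemma 4 and the choice of $K$, Lemma 8 applies to $\nu=\mu\mathbf 1_{S_t}$. Using $dt=(\delta/K)\,ds$ and (6), we get
$$I_2\le64\,e^{K/8}(\delta/K)\,\mathcal E(z)\le e^{K/8}\mathcal E(z).$$
By Lemma 6 and the choice of $\gamma$,
$$4\mathcal E(z)+8I_2\le\tfrac14E+C. \tag{19}$$

**The term $I_3$.** This term occurs only in case (A), where $t^{-n/2}\le t^{-3}$. By (4), Cauchy–Schwarz and (13),
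$$\|P_t(\mu\mathbf 1_{N_t})\|^2\le Ct^{-3}\Big(\int_{N_t}VW\Big)^2\le C(E+1)\,t^{-3}\int_{N_t}V.$$
By Lemma 7, on $N_t$ we have $M\theta_M<2KY$. Since $\theta_M\ge\theta_{\delta/\tau}$, this implies $t>\delta\theta_{\delta/\tau}/(2KY)$. Integrating first in $t$, we find
$$I_3\le C(E+1)\,\theta_{\delta/\tau}^{-2}\int VY^2\le C\,\theta_{\delta/\tau}^{-2}\,(E+1),$$
with $C$ independent of $\tau$. As $\tau\to0$, $\theta_{\delta/\tau}\to\infty$ uniformly in $f$. We can therefore fix $\tau$, independently of $u$ and $f$, so that
$$8I_3\le\tfrac14E+1. \tag{20}$$

**Conclusion.** By (9), $u\le C$ on $\{V\le8/\tau\}$, and hence $w\le C$ there. Thus, by (2),
$$\tau^{-1}\|w\|^2\le\tfrac18\int Vw^2+C\le\tfrac18E+C. \tag{21}$$
Inserting (18)–(21) into (17) gives $E\le\frac78E+C$. Since $E$ is finite, $E\le C$. With (13), this proves (3) for bounded stable solutions, uniformly for $\underline f\le f\le\overline f$. ∎

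## 5. General stable solutions and Corollary 2

We recall a standard fact. If $\bar u\in H_0^1$ is a nonnegative supersolution of (1), then monotone iteration from $0$ produces the minimal solution $v$. It satisfies $v\le\bar u$ and $\mathcal E(v)\le\mathcal E(\bar u)$.

The next lemma adapts an argument of Brezis and Vázquez [BV].

**Lemma 9.** *Let $f$ be admissible and let $u$ be an unbounded stable solution. If $v\le u$ is a solution, then $v=u$.*

*Proof.* Put $\eta=u-v$. By convexity and stability,
$$\mathcal E(\eta)=\int(f(u)-f(v))\eta\le\int f'(u)\eta^2\le\mathcal E(\eta).$$
So equality holds, and $f$ is affine on $[v(x),u(x)]$ for a.e. $x$.

Suppose $\eta\not\equiv0$, and let $\Omega'\Subset\Omega$ be open and connected. Since $-L\eta\ge0$, the weak Harnack inequality gives $\eta\ge c>0$ a.e. in $\Omega'$. The essential range of the Sobolev function $u|_{\Omega'}$ is an interval, and $f$ is affine on $[r-c,r]$ for a dense set of $r$ in this interval. Hence $f$ is affine on the whole interval. Exhausting $\Omega$, we find that $f$ is affine on a half-line. This contradicts superlinearity. ∎

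**End of the proof of Theorem 1.** Let $u$ be an unbounded stable solution. For $k\ge1$ define
$$f_k(0)=f(0),\qquad f_k'(r)=\min\{f'(r),\,k+\log(1+r)\}.$$
These functions are admissible, and $f_1\le f_k\uparrow f$. Since $u$ is a supersolution for $f_k$, there are minimal solutions $u_k\le u$. They increase with $k$ and are bounded in $H^1_0$.

Each $u_k$ belongs to $L^\infty$ by the usual subcritical bootstrap, because $f_k(r)=O(r\log r)$. Each is stable, because $f_k'(u_k)\le f'(u)$. Their limit solves (1), so it equals $u$ by Lemma 9.

Section 4, with $\underline f=f_1$ and $\overline f=f$, gives (3) for $(u_k,f_k)$ uniformly in $k$. Weak compactness in $H^1_0$ and Fatou's lemma give the conclusion for $u$. ∎

**Proof of Corollary 2.** The estimate of Section 4 is uniform for the nonlinearities $\lambda f$ with $\lambda^*/2\le\lambda<\lambda^*$. So $f(u_\lambda)$ is bounded in $L^2$, and $u_\lambda$ is bounded in $H^1_0$. By monotone convergence, $u^*$ is a stable solution for $\lambda^*f$. It therefore suffices to treat stable solutions.

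1. For $n\le6$ we have $H_0^1\subset L^3$, so $f(u)$ is bounded in $L^{3(1+\gamma)}$. Since $3(1+\gamma)>n/2$, Stampacchia's estimate, which holds in any bounded domain, bounds $u$ in $L^\infty$.

2. Sobolev's inequality bounds $f(u)$ in $L^p$ for some $p\in(\frac{2n}{n-2},\frac n2)$. In particular $u$ is bounded in $H_0^1$. By (4), the Green function is at most $C|x-y|^{2-n}$. The Hardy–Littlewood–Sobolev inequality then bounds $u$ in $L^q$, where $\frac1q=\frac1p-\frac2n<\frac{n-6}{2n}$.

3. By (3), $f'(u)$ is bounded in $L^p$ with $p=1+\frac{2+2\gamma}{1-\varepsilon}>\frac n2$. We have $-Lu=c(x)u+f(0)$ with $0\le c\le f'(u)$, and $u$ is bounded in $H^1_0$. The linear $L^\infty$ estimate applies, as in [CSS, Corollary 2.2].

4. Since $f(u)\ge f(0)>0$, (3) bounds $f(u)$ in $H^1$. Elliptic regularity gives the $H^3$ bound. ∎

## 6. Proof of Theorem 3

We prescribe an oscillating radial profile and read off $f$ from it. For the Laplacian in dimensions $n\ge10$, oscillating examples were constructed by Villegas [V]. Here the coefficient oscillates too, which allows lower dimensions.

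Put $m=n-2$.

**Step 1: reduction to a differential inequality.** Suppose that $p,q,R$ are smooth periodic functions on $\mathbb R$ such that
$$p,q>0,\qquad\operatorname{mean}p=\beta+2,\qquad\operatorname{mean}q=m-\beta,\qquad R'+R^2-mR+pq\le0. \tag{22}$$
For $t\ge0$ define
$$G=\exp\int_0^tp,\qquad v=\exp\int_0^t(m-q),\qquad U=\int_0^tv,\qquad h=\frac{pG}v.$$
Then $G\asymp e^{(\beta+2)t}$, $v\asymp1+U\asymp e^{\beta t}$ and $h\asymp e^{2t}$.

Define $f$ by $f(U(t))=G(t)$. Then $f$ is smooth and $f'(U)=h$, so $f$ and $f'$ have the stated growth. Moreover, $f$ is convex provided that
$$\frac{h'}h=\frac{p'}p+p+q-m\ge0. \tag{23}$$

Next set
$$\omega=\frac{e^{-mt}pq}h,\qquad\rho(t)=\Big(n\int_t^\infty\omega\Big)^{1/n}.$$
Then $\omega\asymp e^{-nt}$ and $-\rho^{n-1}\rho'=\omega$, so $\rho\asymp-\rho'\asymp e^{-t}$. Let $B$ be the ball of radius $\rho(0)$. On $B\setminus\{0\}$ use the coordinate $t$ given by $|x|=\rho(t)$, and define
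$$a=e^{-mt}|\rho'|\rho^{1-n}\asymp1,\qquad u=U(t).$$
For a radial function $\psi=\psi(t)$,
$$L\psi=\operatorname{div}(a\nabla\psi)=\omega^{-1}(e^{-mt}\psi')'=\frac h{pq}(\psi''-m\psi').$$
Since $U''-mU'=-qv$, we get $-Lu=G=f(u)$ in $B\setminus\{0\}$. Also $u=0$ on $\partial B$ and $1+u\asymp|x|^{-\beta}$.

Because $n>2+2\beta$,
$$|\nabla u|\asymp|x|^{-\beta-1}\in L^2(B),\qquad f(u)\asymp|x|^{-\beta-2}\in L^{2n/(n+2)}(B).$$
So $u\in H^1_0(B)$. Since $C_c^\infty(B\setminus\{0\})$ is dense in $H^1_0(B)$, $u$ solves (1) in $B$.

The positive function $\varphi=\exp\int_0^tR$ satisfies
$$L\varphi+f'(u)\varphi=\frac h{pq}\,(R'+R^2-mR+pq)\,\varphi\le0.$$
Testing with $\psi^2/\varphi$ gives (2) for $\psi\in C_c^\infty(B\setminus\{0\})$. By density and Fatou's lemma, $u$ is stable. Multiplying $a$ and $f$ by the same constant, we may assume $a\ge1$.

**Step 2: the case $n>2+2\beta$.** Take smooth nonnegative $1$-periodic functions $b_1,b_2$ with mean $1$ and disjoint supports. Put
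$$p=(\beta+2)\big((1-\epsilon)b_1+\epsilon\big),\qquad q=(m-\beta)\big((1-\epsilon)b_2+\epsilon\big),\qquad R=\frac m2.$$
For small $\epsilon>0$ we have $pq\le m^2/4$, so (22) holds.

**Step 3: convex $f$ when $n>6+2\beta$.** Now $\beta+2<m/2$. Fix $p_0\in(\beta+2,m/2)$ and put $b=m/2-p_0>0$. For large $\ell$, choose smooth $\ell$-periodic functions $\chi,\kappa\ge0$ such that:

* $|\chi'|\le1$, $\chi=2\log\ell$ on $[0,1]$, and $\chi$ vanishes outside a set of length $O(\log\ell)$ per period;
* $\kappa$ is supported in $[0,1]+\ell\mathbb Z$, has mean $2$, and satisfies $\kappa\le4\ell$.

Let $p=c_\ell e^{-\chi}$, with $c_\ell$ chosen so that $p$ has mean $\beta+2$. The mean of $e^{-\chi}$ tends to $1$ as $\ell\to\infty$, so $c_\ell\le p_0$ for large $\ell$. Then
$$p\le p_0,\qquad|p'/p|\le1,\qquad p\kappa\le4p_0/\ell.$$
Define
$$q=m+\kappa-p-\frac{p'}p,\qquad R=p+b.$$
Then $q\ge m/2-1>0$, and $q$ has mean $m-\beta$. Condition (23) holds because $h'/h=\kappa\ge0$. Finally,
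$$R'+R^2-mR+pq=b(2p+b-m)+p\kappa\le-b^2+\frac{4p_0}\ell,$$
which is negative for large $\ell$. So (22) holds and $f$ is admissible.

**Step 4: in Step 3, $u$ is extremal.** We use the concave truncation of [BCMR]. The function $T(r)=\int_0^r1/f$ is bounded. For $\lambda\in(0,1)$ put $\Psi=T^{-1}(\lambda T)$. Then $\Psi$ is bounded, $\Psi(r)\le r$, and
$$\Psi'=\frac{\lambda f(\Psi)}f\le1,\qquad\Psi''=\frac{\lambda f(\Psi)\,(\lambda f'(\Psi)-f')}{f^2}\le0.$$
Hence $\Psi(u)\in H_0^1$ is a bounded supersolution for $\lambda f$. It follows that $\lambda^*\ge1$, and that $u_\lambda\le u$ for $\lambda<1$.

If $\lambda^*>1$, the minimal solution for $\lambda=1$ would be bounded and would lie below $u$, contradicting Lemma 9. Thus $\lambda^*=1$. Then $u^*\le u$ solves (1), and Lemma 9 gives $u^*=u$. ∎
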